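\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\ov}{\overline}

\begin{document}
\title{Lifting algebraic cycles on smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Chow class on a smooth affine variety over a field is the pull-back of a Chow class on a smooth scheme over $\Z$. In particular, cycles in characteristic $p$ lift to characteristic $0$ up to rational equivalence, along any henselian or formal lifting of the variety. The result holds with integral coefficients in every codimension, and the proof does not use resolution of singularities.
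\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that algebraic cycles on a smooth affine variety of characteristic $p$ lift to characteristic $0$ up to rational equivalence, with no denominators.

Many invariants do not distinguish a ring $A$ from $A/I$ when the pair $(A,I)$ is henselian. This is so for vector bundles, and by Gabber \cite{Gabber} for \'etale cohomology with torsion coefficients. When $A$ is regular and $X=\Spec(A/I)$ is smooth over a field $k$, one may ask whether the restriction map $\CH^i(A)\to\CH^i(X)$ is surjective. The basic example is the formal lifting of $X$ over the Witt vectors of a perfect field. For projective varieties there are Hodge-theoretic obstructions to such a statement (see \cite{BEK}), but they vanish in the affine case.

Some cases are classical. If $A\to A/I$ is a map of $k$-algebras, then it has a section, so the question really concerns mixed characteristic. Chern classes lift, and $c_i(\cO_Z)=\pm(i-1)!\,[Z]$ for a subvariety $Z$ of codimension $i$ by \cite[Example 15.3.1]{Fulton}. Hence the cokernel is killed by $(i-1)!$, which settles the question for $i\le2$ and with rational coefficients. Subvarieties that are local complete intersections also lift, by lifting their equations. This covers $0$-cycles, whose lifting in projective families is studied in \cite{KEW} and \cite{Luders}. A general subvariety, however, may have singularities that do not lift \cite{Vakil}, and cycles cannot always be moved to smooth ones \cite{HRT}. We know of no earlier result in all codimensions that improves on the bound $(i-1)!$. Our main theorem, proved in \S\ref{sec:proof}, removes it:

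\begin{thm}\label{thm:lift}
Let $(A,I)$ be a henselian pair such that $A$ is regular and $X=\Spec(A/I)$ is smooth over a field. Then the restriction map $\CH^i(A)\to\CH^i(X)$ is surjective for every $i\ge0$.
\end{thm}

There is also a universal form of the theorem, in which no lifting of $X$ is specified:

\begin{thm}\label{thm:univ}
Let $X$ be a smooth affine scheme over a field, and let $\alpha\in\CH^i(X)$. Then there are a smooth affine $\Z$-scheme $S$, a morphism $h:X\to S$ and a class $\beta\in\CH^i(S)$ such that $h^*\beta=\alpha$.
\end{thm}

In other words, Fulton's Chow cohomology \cite{Fulton75}, formed with smooth $\Z$-schemes as targets, surjects onto $\CH^i(X)$. See \cite{EM} and \cite[\S2]{Aoki} for the relation of this colimit to motivic cohomology. As applications, we show in \S\ref{sec:cor} that the isomorphism $K_0(A)\simeq K_0(X)$ identifies the codimension filtrations, and that an operation on Chow groups in characteristic $p$ is determined by its values on classes defined over $\Z$.

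Both theorems rest on a moving lemma. Call a class on $X$ a \emph{finite Euler class} if it is the push-forward of the localized Euler class of a section of a vector bundle on a smooth affine $X$-scheme, where the zero scheme of the section is finite over $X$ (Definition \ref{defn:chart}). The equations of such a class are subject to no relations, so their coefficients can be lifted freely. The following is Theorem \ref{thm:moving}:

\begin{thm}\label{thm:moving intro}
The Chow groups of a smooth affine scheme over any field are generated by finite Euler classes.
\end{thm}

The closest earlier result is the theorem of Koll\'ar and Voisin \cite[Theorem 1.6]{KV} that every cycle on a smooth projective variety of characteristic $0$ is a flat push-forward of intersections of divisors. Their proof begins by resolving the singularities of the cycle. Replacing resolutions by alterations \cite{deJong} would bring the denominators back. Finite schemes with a virtual class of the above kind also appear in \cite{EHKSY}, as a local model for algebraic cobordism.

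Here is an outline of the proof of Theorem \ref{thm:moving intro}. Let $Z\subset X$ be a subvariety. In \S\ref{sec:lci} we construct a projective birational morphism $Y\to Z$, where $Y$ is a local complete intersection. We write the function field of $Z$ as a tower of simple extensions, and at each level we take a finite set of polynomials that is closed under expansion of one member in powers of another. These functions embed an open subset of $Z$ into a torus. For each weight, the expansions supply a triangular system of equations whose initial forms are a regular sequence, so a tropical compactification in the sense of Tevelev \cite{Tevelev} is a local complete intersection. The expansions are those of MacLane's key polynomials \cite{MacLane}. The idea of improving singularities by a re-embedding followed by one toric modification is due to Teissier \cite{Teissier}. Cohen--Macaulay modifications were constructed by other methods in \cite{Kawasaki} and \cite{MacBrough}.

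The variety $Y$ is usually not affine, so it need not lift. In \S\ref{sec:finite} we remove the positive dimensional fibers of $Y\to X$. A global version of Quillen's trick \cite[\S7, Theorem 5.11]{Quillen} makes $Y$ a Cartier divisor on a local complete intersection whose fibers over $X$ are no larger. Moving this divisor in its linear equivalence class lowers the fiber dimension by one. The lifting itself is carried out in \S\ref{sec:lift}.

We do not prove that the restriction map is injective. See Remark \ref{remk:inj}.

\bigskip

\textbf{Conventions.} Regular rings are noetherian. A variety is an integral separated scheme of finite type over a field $k$. A $k$-scheme is \emph{lci} if it is of finite type and its local rings are complete intersections. We count the empty scheme as lci.

\section{Chow groups and finite Euler classes}

In this section we fix the intersection theory that we use, and introduce the classes that will be lifted.

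\subsection{Pull-back maps}\label{sec:pullback}
For a regular scheme $S$, let $\CH^i(S)$ be the group of codimension $i$ cycles modulo rational equivalence. We write $\CH^i(A)$ when $S=\Spec(A)$. For separated schemes of finite type over $S$, we have proper push-forwards, flat pull-backs and refined Gysin maps of regular immersions, with their usual compatibilities \cite[\S20.1]{Fulton}. A closed immersion of regular schemes is a regular immersion, and the restriction map in Theorem \ref{thm:lift} is its Gysin map.

Let $S$ be a smooth $\Z$-scheme, let $X$ be a smooth $k$-scheme, and let $k_0\subset k$ be the prime field. For a morphism $h:X\to S$, the pull-back $h^*$ is the composite
\[
\CH^i(S)\to\CH^i(S_{k_0})\to\CH^i(S_k)\to\CH^i(X\times_kS_k)\to\CH^i(X).
\]
The last arrow is the Gysin map of the graph. The first is a Gysin map if $k_0$ is finite, and a flat pull-back otherwise. The other two are flat pull-backs.

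\subsection{Charts}

\begin{defn}\label{defn:chart}
Let $S$ be an affine scheme. A \emph{chart of codimension $i$} over $S$ is a triple $c=(M,E,s)$ such that
\begin{enumerate}
\item $M$ is a smooth affine $S$-scheme of some constant relative dimension $n$,
\item $E$ is a vector bundle of rank $n+i$ on $M$, and
\item $s$ is a section of $E$ whose zero scheme $Z(s)$ is finite over $S$.
\end{enumerate}
If $S$ is regular, the refined Gysin map of the zero section of $E$ sends $[M]$ to a class on $Z(s)$, the localized Euler class \cite[\S14.1]{Fulton}. Its push-forward $[c]\in\CH^i(S)$ is called a \emph{finite Euler class}. We let $\CH^i_{\fin}(S)\subset\CH^i(S)$ be the subgroup generated by these classes.
\end{defn}

We impose no condition on the dimension of $Z(s)$. So for any morphism $S'\to S$ of affine schemes, the base change $c_{S'}$ is again a chart.

\begin{lem}\label{lem:base change}
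Let $h:S'\to S$ be a morphism of regular affine schemes that is flat or a closed immersion. Then $h^*[c]=[c_{S'}]$ for every chart $c$ over $S$. The same holds for the pull-back in \S\ref{sec:pullback}, when $X$ and $S$ are affine.
\end{lem}

\begin{proof}
The class $[c]$ is obtained from $[S]$ by a flat pull-back, a refined Gysin map and a proper push-forward. Each of these commutes with $h^*$ by \cite[Proposition 1.7, Theorems 6.2 and 6.4]{Fulton}. The last assertion follows by composition.
\end{proof}

\begin{lem}\label{lem:finite lci}
Let $X$ be a smooth affine $k$-variety of dimension $d$. Let $f:Y\to X$ be a finite morphism, where $Y$ is lci of pure dimension $d-i$. Then $f_*[Y]$ is a finite Euler class.
\end{lem}

\begin{proof}
Choose a closed immersion $Y\subset\A^n_X$ over $X$. It is a regular immersion of codimension $n+i$. By \cite[Tag 07M5]{Stacks}, a vector bundle on a closed subscheme of an affine scheme extends to an affine \'etale neighborhood. Hence there is an affine \'etale $\A^n_X$-scheme $M$, in which the preimage of $Y$ is $Y$ itself, with a vector bundle $E$ of rank $n+i$ such that $E^\vee|_Y\simeq J/J^2$. Here $J$ is the ideal of $Y$ in $M$.

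Since $E^\vee$ is projective, the surjection $E^\vee\to J/J^2$ lifts to a map $s:E^\vee\to J$. By Nakayama's lemma, $s$ becomes surjective after we invert a function that is congruent to $1$ modulo $J$. Then $s$ is a regular section of $E$ with $Z(s)=Y$, so its localized Euler class is $[Y]$ by \cite[Proposition 14.1]{Fulton}.
\end{proof}

\section{Moving cycles I: complete intersection models}\label{sec:lci}

The goal of \S\ref{sec:lci} is the following substitute for resolution of singularities. The field $k$ is arbitrary.

\subsection{The statement and good sets}

\begin{prop}\label{prop:model}
For every affine $k$-variety $Z$, there is a projective birational morphism $Y\to Z$ from an lci variety $Y$.
\end{prop}

The proof is given in \S\ref{sec:tropical}. It uses a system of functions on $Z$ all of whose initial degenerations are lci.

\begin{defn}\label{defn:good}
Let $F$ be a field extension of $k$, and let $\Phi\subset F^\times$ be a finite set. For $w=(w_\varphi)\in\Z^\Phi$, put
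\[
R_w(\Phi):=k\big[\,t,\ (t^{-w_\varphi}\varphi)^{\pm1}\ \big|\ \varphi\in\Phi\,\big]\subset F[t^{\pm1}].
\]
We say that $\Phi$ is \emph{good} if $R_w(\Phi)/(t)$ is lci for every $w$.
\end{defn}

We write $\langle\Phi\rangle\subset F^\times$ for the subgroup generated by $\Phi$. Every element of $\langle\Phi\rangle$ is of the form $t^eu$, with $e\in\Z$ and $u\in R_w(\Phi)^\times$.

\subsection{Expansions of polynomials}
Let $K$ be a field, and let $q\in K[x]$ be monic and nonconstant. Every $\varphi\in K[x]$ has a unique \emph{$q$-expansion} $\varphi=\sum_\nu a_\nu q^\nu$ with $\deg a_\nu<\deg q$. We call the $a_\nu$ its coefficients.

\begin{defn}\label{defn:closed}
A finite set $\Psi\subset K[x]$ of monic nonconstant polynomials is \emph{closed} if, for all $\varphi,q\in\Psi$ with $\deg q\le\deg\varphi$, every nonconstant coefficient of the $q$-expansion of $\varphi$ is a scalar multiple of a member of $\Psi$.
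\end{defn}

\begin{lem}\label{lem:closure}
A finite set of monic nonconstant polynomials of degree at most $n$ can be enlarged to a closed set by adding polynomials of degree less than $n$.
\end{lem}

\begin{proof}
A coefficient of degree $\delta$ can only come from a pair $\varphi,q$ of polynomials that both have degree greater than $\delta$. For $\delta=n-1,n-2,\dots,1$ in turn, add the monic multiples of all coefficients of degree $\delta$ that come from pairs in the set constructed so far. Each step adds finitely many polynomials, and creates no new coefficient of degree $\ge\delta$.
\end{proof}

\begin{prop}\label{prop:good}
Let $F$ be a finitely generated field extension of $k$, and let $G\subset F^\times$ be a finite set. Then there is a good set $\Phi\subset F^\times$ with $G\subset\langle\Phi\rangle$.
\end{prop}

\begin{proof}
If $F=k$, then $R_w(G)$ is $k[t]$ or $k[t^{\pm1}]$, so $G$ is good. By induction on the number of generators, we may assume that $F=K(\xi)$ with $\xi\notin K$, and that the proposition holds for $K$. If $\xi$ is algebraic over $K$, let $\mu\in K[x]$ be its minimal polynomial.

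Write each element of $G$ as $c\,\psi(\xi)/\psi'(\xi)$, with $c\in K^\times$ and $\psi,\psi'\in K[x]$ monic. In the algebraic case, take $\psi$ and $\psi'$ of degree less than $\deg\mu$. By Lemma \ref{lem:closure}, there is a closed set $\Psi$ containing $x$ and all the nonconstant $\psi,\psi'$. In the algebraic case, we choose $\Psi$ to contain $\mu$ as its only member of maximal degree. List its members in order of nondecreasing degree as
\[
\varphi_1=x,\ \varphi_2,\ \dots,\ \varphi_m .
\]
Choose a good set $\Phi_K\subset K^\times$ such that $\langle\Phi_K\rangle$ contains the constants $c$, and also the leading coefficient of each nonzero polynomial $a_\nu$ that occurs in an expansion as in Definition \ref{defn:closed}. Put
\[
\Phi:=\Phi_K\sqcup\{\varphi_1(\xi),\dots,\varphi_{m'}(\xi)\},
\]
where $m'=m$ in the transcendental case and $m'=m-1$ in the algebraic case. Then $G\subset\langle\Phi\rangle$. We show that $\Phi$ is good.

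Fix $w\in\Z^\Phi$, and let $w_j$ be the weight of $\varphi_j(\xi)$. Define subrings of $K(x)[t^{\pm1}]$ by
\[
A_0:=R_w(\Phi_K),\qquad A_j:=A_{j-1}[v_j^{\pm1}],\quad\text{where }v_j:=t^{-w_j}\varphi_j\quad(1\le j\le m').
\]
Consider the following condition.

\begin{quote}
$(\ast_j)$ The ring $A_j/(t)$ is lci. Moreover, there are an index $1\le l\le j$ and a quotient ring $C$ of $A_{l-1}/(t)$ such that $A_j/(t)$ is, as an $A_{l-1}$-algebra, a localization of the Laurent polynomial ring $C[V^{\pm1}]$, with $V$ mapping to $v_l$.
\end{quote}

The zero ring is allowed as a localization. Since $A_1$ is a Laurent polynomial ring over $A_0$, condition $(\ast_1)$ holds with $l=1$ and $C=A_0/(t)$.

\medskip

\textbf{Claim:} \emph{Suppose that $j<m$ and that $(\ast_j)$ holds. Then $\varphi_{j+1}=t^eP$ for some $e\in\Z$ and some $P\in A_j$ whose image in $A_j/(t)$ is a nonzerodivisor.}

Let $l$ be as in $(\ast_j)$, and take the $\varphi_l$-expansion $\varphi_{j+1}=\sum_\nu a_\nu\varphi_l^\nu$. Each nonzero $a_\nu$ is an element of $\langle\Phi_K\rangle$, or the product of such an element and a member of $\Psi$ of degree less than $\deg\varphi_l$. Such a member precedes $\varphi_l$ in our list. So $a_\nu$ is a power of $t$ times a unit $u_\nu$ of $A_{l-1}$. Hence
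\[
\varphi_{j+1}=t^eP,\qquad P=\sum_{a_\nu\ne0}t^{e_\nu}u_\nu v_l^\nu,\qquad\min_\nu e_\nu=0,
\]
for suitable integers $e$ and $e_\nu$. Modulo $t$, the element $P$ is the image of $\sum_{e_\nu=0}u_\nu V^\nu\in C[V^{\pm1}]$. The top coefficient of this polynomial is a unit. So it is a nonzerodivisor, and it remains one in any localization. This proves the Claim.

\medskip

We now deduce $(\ast_{j+1})$ from $(\ast_j)$, for $j<m'$. Put $a:=w_{j+1}-e$, so that $v_{j+1}=t^{-a}P$.

\textbf{Case 1:} $a<0$. The unit $v_{j+1}$ of $A_{j+1}$ is divisible by $t$. So $A_{j+1}/(t)=0$, and $(\ast_{j+1})$ holds.

\textbf{Case 2:} $a=0$. Then $A_{j+1}=A_j[1/P]$, and $(\ast_{j+1})$ holds with the same $l$ and $C$.

\textbf{Case 3:} $a>0$. Put $Q:=t^aV-P$. The map $A_j[V^{\pm1}]/(Q)\to A_{j+1}$ sending $V$ to $v_{j+1}$ is surjective, and it is bijective after inverting $t$. Its source has no $t$-torsion. Indeed, if $tg=Qg'$ in the domain $A_j[V^{\pm1}]$, then $t$ divides $g'$ by the Claim, so $Q$ divides $g$. The map is therefore an isomorphism, and
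\[
A_{j+1}/(t)=\big(A_j/(t,P)\big)[V^{\pm1}].
\]
The quotient of an lci ring by a nonzerodivisor is lci. So $(\ast_{j+1})$ holds with $l=j+1$ and $C=A_j/(t,P)$.

By induction, $(\ast_{m'})$ holds. If $\xi$ is transcendental, then $R_w(\Phi)\simeq A_m$, and we are done.

Suppose that $\xi$ is algebraic. The Claim for $j=m-1$ gives $\mu=t^eP$, and the substitution $x\mapsto\xi$ defines a surjection
\begin{equation}\label{eqn:algebraic}
A_{m-1}/(P)\to R_w(\Phi).
\end{equation}
As in Case 3, the source has no $t$-torsion. The $x$-expansions show that all the $\varphi_j$ have coefficients in $B:=A_0[1/t]\subset K[t^{\pm1}]$. So after inverting $t$, the source is a localization of $B[x]/(\mu)$. As $\mu$ is monic, this last ring is a free $B$-module and embeds into $F[t^{\pm1}]$. Hence \eqref{eqn:algebraic} is an isomorphism. Thus $R_w(\Phi)/(t)=A_{m-1}/(t,P)$, which is lci by $(\ast_{m-1})$ and the Claim.
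\end{proof}

\subsection{Proof of Proposition \ref{prop:model}}\label{sec:tropical}
We use Tevelev's construction of tropical compactifications \cite{Tevelev}. We give the details, since $k$ need not be algebraically closed.

Let $F=k(Z)$, and let $Z\subset\A^n$ be a closed immersion given by nonzero functions $g_1,\dots,g_n$. By Proposition \ref{prop:good}, there is a good set $\Phi\subset F^\times$ such that all $g_j$ lie in $\langle\Phi\rangle$. Let $T=\mathbb{G}_m^\Phi$, the dense torus of $\PP^m$ with $m=|\Phi|$. Let $U\subset T$ be the closed subvariety with coordinate ring $k[\varphi^{\pm1}\mid\varphi\in\Phi]\subset F$. Its function field is $F$, and each $g_j$ is the restriction of a character $\chi_j$ of $T$.

Consider the two morphisms
\[
T\to\PP^n,\quad\tau\mapsto(1:\chi_1(\tau):\dots:\chi_n(\tau)),\qquad\quad
T\to{\rm Hilb}(\PP^m),\quad\tau\mapsto\tau^{-1}U',
\]
where $U'$ is the closure of $U$ in $\PP^m$. In Pl\"ucker coordinates, the second is also given by scalar multiples of characters. A morphism of this kind extends to the toric variety of any fan that refines the normal fan of the polytope spanned by the characters. So there is a smooth projective toric variety $P\supset T$ to which both extend. Let $\ov U$ be the closure of $U$ in $P$.

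Pull the universal family of the Hilbert scheme back to $P$, and intersect it with $P\times T$. We obtain a closed subscheme $\cV\subset P\times T$ that is flat over $P$, with
\[
\cV|_T=\{(\tau,v)\in T\times T\mid\tau v\in U\}.
\]
By flatness, $\cV$ is the scheme-theoretic closure of $\cV|_T$. This has two consequences. First, the automorphism $(y,v)\mapsto(vy,v)$ of $P\times T$ carries $\cV$ onto $\ov U\times T$. Second, $\cV$ is stable under the action $\tau\cdot(y,v)=(\tau y,\tau^{-1}v)$, so its geometric fibers over any one $T$-orbit are isomorphic.

For $w\in\Z^\Phi$, the cocharacter $t\mapsto(t^{w_\varphi})_\varphi$ extends to a morphism $\lambda_w:\A^1\to P$. Each $T$-orbit of $P$ contains a point $\lambda_w(0)$. The closed subscheme $\lambda_w^*\cV\subset\A^1\times T$ is flat over $\A^1$. Over $\mathbb{G}_m$, its coordinate ring is $\cO(U)[t^{\pm1}]$, with $v_\varphi=t^{-w_\varphi}\varphi$. Hence $\lambda_w^*\cV=\Spec R_w(\Phi)$, and the fiber of $\cV$ over $\lambda_w(0)$ is $\Spec\big(R_w(\Phi)/(t)\big)$. This is lci, because $\Phi$ is good.

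So $\cV$ is flat with lci fibers over the smooth variety $P$. It follows that $\cV\simeq\ov U\times T$ is lci, and hence so is $\ov U$. The morphism $P\to\PP^n$ maps $\ov U$ birationally onto the closure of $Z$. We take $Y\subset\ov U$ to be the preimage of $\A^n$. \qed

\section{Moving cycles II: removing the fibers}\label{sec:finite}

In this section we pass from projective lci schemes over $X$ to finite ones. The curve fibration that we need is constructed in \S\ref{sec:curves}, and the moving lemma is proved in \S\ref{sec:moving}.

\subsection{Two preparatory lemmas}

\begin{lem}\label{lem:monic}
Let $R$ be a ring, let $B$ be a finite algebra over the polynomial ring $R[\delta_1,\dots,\delta_m]$, and let $\sigma_1,\dots,\sigma_m\in B$. Then $B/(\sigma_1+\delta_1^N,\dots,\sigma_m+\delta_m^N)$ is finite over $R$ for all large $N$.
\end{lem}

\begin{proof}
Choose integral equations $\sigma_j^n+b_{j1}\sigma_j^{n-1}+\dots+b_{jn}=0$, with $b_{jl}\in R[\delta_1,\dots,\delta_m]$. Let $N$ exceed the total degrees of all the $b_{jl}$. In the quotient, we may substitute $-\delta_j^N$ for $\sigma_j$. This expresses $\delta_j^{Nn}$ as a polynomial of total degree less than $Nn$. By induction on the total degree, the image of $R[\delta_1,\dots,\delta_m]$ is spanned over $R$ by the monomials with all exponents less than $Nn$. The quotient is finite over this image.
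\end{proof}

The next lemma is an easy case of the avoidance theorem of Gabber, Liu and Lorenzini \cite{GLL}.

\begin{lem}\label{lem:slice}
Let $k$ be infinite, and let $X$ be a $k$-variety of dimension $d\ge1$. Let $W\subset X\times\PP^m$ be a closed subscheme whose fibers over $X$ have dimension at most $e$, where $e\ge1$. Then for each $n\ge d$, there is a hypersurface $H\subset\PP^m$ of degree $n$ such that $X\times H$ contains no irreducible component of $W$, and the fibers of $W\cap(X\times H)$ over $X$ have dimension at most $e-1$.
\end{lem}

\begin{proof}
Let $L$ be the affine space of forms of degree $n$. Let $\Sigma\subset X\times L$ be the set of pairs $(x,\theta)$ with $\dim(W_x\cap\{\theta=0\})\ge e$. It is closed, by semicontinuity of the fiber dimension. For a geometric point $x$, the fiber $\Sigma_x$ consists of the forms that vanish on some $e$-dimensional component of $W_x$. A projective variety of positive dimension imposes at least $n+1$ conditions on forms of degree $n$. Hence $\dim\Sigma\le d+\dim L-(n+1)<\dim L$. So a general form lies outside the image of $\Sigma$. It also vanishes on no component of $W$.
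\end{proof}

\subsection{A family of curves through the cycle}\label{sec:curves}

We work in the following set-up:

\begin{quote}
\textbf{Situation $(\dagger)$:} $X$ is a smooth affine variety of dimension $d$ over an infinite field $k$, and $\Omega^1_{X/k}$ is free. The morphism $f:Y\to X$ is projective, with fibers of dimension at most $e$. The scheme $Y$ is nonempty and lci, of pure dimension $r<d$.
\end{quote}

\begin{prop}\label{prop:curves}
In Situation $(\dagger)$, there are an lci scheme $W$ of pure dimension $r+1$ and a projective morphism $g:W\to X$ with fibers of dimension at most $e$, such that $Y$ is isomorphic over $X$ to an effective Cartier divisor on $W$.
\end{prop}

\begin{proof}
Let $Z\subset X$ be the scheme-theoretic image of $f$, so that $\dim Z<d$. By Noether normalization \cite[Theorem 13.3]{Eisenbud}, there is a finite morphism $(\ell_1,\dots,\ell_d):X\to\A^d$ such that $\ell_d$ lies in the ideal of $Z$.

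Let $B=\cO(X)\otimes_k\cO(X)$, and let $J\subset B$ be the ideal of the diagonal. Choose $\sigma_1,\dots,\sigma_d\in J$ that map to a basis of $J/J^2=\Omega^1_{X/k}$, and put $\delta_j:=\ell_j\otimes1-1\otimes\ell_j\in J$. For $N\ge2$, let
\[
V:=\{\sigma_1+\delta_1^N=\dots=\sigma_{d-1}+\delta_{d-1}^N=0\}\subset X\times X .
\]
It contains the diagonal. Since $\delta_j^N\in J^2$, the Jacobian criterion shows that ${\rm pr}_2:V\to X$ is smooth of relative dimension $1$ along the diagonal.

The ring $B$ is finite over $R[\delta_1,\dots,\delta_{d-1}]$, both for $R=\cO(X)\otimes k[\ell_d]$ and for $R=k[\ell_d]\otimes\cO(X)$. By Lemma \ref{lem:monic}, we may therefore choose $N$ such that both morphisms
\begin{equation}\label{eqn:finite}
{\rm id}\times\ell_d:V\to X\times\A^1,\qquad\ell_d\times{\rm id}:V\to\A^1\times X
\end{equation}
are finite.

Let $W\subset X\times Y$ be the preimage of $V$ under ${\rm id}\times f$, and let $g:W\to X$ be the first projection. Since $\ell_d$ vanishes on $Z$, the first morphism in \eqref{eqn:finite} shows that $V\cap(X\times Z)$ is finite over the first factor $X$. The morphism $W\to V\cap(X\times Z)$ is a base change of $Y\to Z$. So $g$ is projective, with fibers of dimension at most $e$.

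The second morphism in \eqref{eqn:finite} shows that $W$ is finite over $\A^1\times Y$, so $\dim W\le r+1$. On the other hand, $W$ is defined by $d-1$ equations in $X\times Y$, which is lci of pure dimension $d+r$. Hence $W$ is lci of pure dimension $r+1$.

Finally, $y\mapsto(f(y),y)$ is a section of $W\to Y$, along which this morphism is smooth of relative dimension $1$. Its image is therefore an effective Cartier divisor, and $g$ restricts to $f$ on it.
\end{proof}

\subsection{The moving lemma}\label{sec:moving}

\begin{prop}\label{prop:finite}
In Situation $(\dagger)$, we have $f_*[Y]\in\CH^{d-r}_{\fin}(X)$.
\end{prop}

\begin{proof}
We use induction on $e$. If $e=0$, then $f$ is finite and Lemma \ref{lem:finite lci} applies. Let $e\ge1$, and take $g:W\to X$ as in Proposition \ref{prop:curves}. Then
\[
f_*[Y]=g_*\big(c_1(\cO_W(Y))\cap[W]\big).
\]
Every line bundle on $W$ is a difference of two line bundles that are very ample over $X$. So it suffices to show that $g_*(c_1(\cO(1))\cap[W])\in\CH^{d-r}_{\fin}(X)$ for each closed immersion $W\subset X\times\PP^m$ over $X$.

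For $n=d$ and $n=d+1$, let $D_n\subset W$ be cut out by a hypersurface of degree $n$ as in Lemma \ref{lem:slice}. The scheme $W$ is Cohen--Macaulay, and $D_n$ contains none of its components. So $D_n$ is an effective Cartier divisor, and it is either empty or lci of pure dimension $r$. Its fibers over $X$ have dimension at most $e-1$. By the induction hypothesis,
\[
g_*\big(c_1(\cO(1))\cap[W]\big)=g_*[D_{d+1}]-g_*[D_d]\in\CH^{d-r}_{\fin}(X).\qedhere
\]
\end{proof}

We can now prove the main result of \S\ref{sec:lci} and \S\ref{sec:finite}:

\begin{thm}\label{thm:moving}
Let $X$ be a smooth affine scheme over a field $k$. Then $\CH^i_{\fin}(X)=\CH^i(X)$ for every $i\ge0$.
\end{thm}

\begin{proof}
We may assume that $X$ is connected. The class $[X]$ is that of the chart $(X,0,0)$, so we may assume that $i\ge1$.

\textbf{Case 1:} Suppose that $k$ is infinite and $\Omega^1_{X/k}$ is free. Let $Z\subset X$ be a subvariety of codimension $i$. Take $Y\to Z$ as in Proposition \ref{prop:model}, and let $f:Y\to X$ be the composite. Then $[Z]=f_*[Y]$, which lies in $\CH^i_{\fin}(X)$ by Proposition \ref{prop:finite}.

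\textbf{Case 2:} Suppose only that $k$ is infinite. Choose a vector bundle $\mathcal{N}$ on $X$ such that $\Omega^1_{X/k}\oplus\mathcal{N}$ is free. Let $\pi:X'=\Spec({\rm Sym}\,\mathcal{N})\to X$ be the projection, and let $z$ be its zero section. Since $X'$ is affine, $\Omega^1_{X'/k}\simeq\pi^*(\Omega^1_{X/k}\oplus\mathcal{N})$ is free. For $\alpha\in\CH^i(X)$, Case 1 gives $\pi^*\alpha\in\CH^i_{\fin}(X')$. Hence $\alpha=z^*\pi^*\alpha\in\CH^i_{\fin}(X)$ by Lemma \ref{lem:base change}.

\textbf{Case 3:} Suppose that $k$ is finite. Let $\alpha\in\CH^i(X)$, and let $\ell$ be a prime. Over the $\Z_\ell$-extension of $k$, Case 2 writes $\alpha$ as an integral combination of finite Euler classes. The charts and the rational equivalence are defined over a finite subextension $k'$. As $X_{k'}\to X$ is finite \'etale, a chart over $X_{k'}$ is also a chart over $X$. Pushing forward, we find that $[k':k]\,\alpha\in\CH^i_{\fin}(X)$. Here $[k':k]$ is a power of $\ell$. Applying this to two different primes gives $\alpha\in\CH^i_{\fin}(X)$.
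\end{proof}

\section{Lifting and conclusion}\label{sec:lift}

\subsection{Lifting charts}

\begin{prop}\label{prop:lift chart}
Let $(A,I)$ be any henselian pair. Then every chart over $A/I$ is the base change of a chart of the same codimension over $A$.
\end{prop}

\begin{proof}
Let $(M,E,s)$ be a chart over $A/I$. Smooth algebras lift along surjections of rings (see \cite{Elkik} and \cite[Tag 07M8]{Stacks}), so $M$ is the reduction of a smooth affine $A$-scheme $\widetilde M$. After replacing $\widetilde M$ by an affine \'etale neighborhood of $M$, the bundle $E$ lifts to a vector bundle $\widetilde E$ by \cite[Tag 07M5]{Stacks}. Discarding an open and closed subset that misses $M$, we may assume that the relative dimension and the rank are constant. Since $\widetilde M$ is affine, $s$ lifts to a section $\tilde s$ of $\widetilde E$.

Write $Z(\tilde s)=\Spec(B)$. The $A$-algebra $B$ is of finite type, and $B/IB$ is finite over $A/I$. Let $B'$ be the integral closure of $A$ in $B$. By Zariski's main theorem in the form of \cite[Tag 09XH]{Stacks}, there is a decomposition $B'/IB'=B/IB\times C$, and there is an element $b\in B'$ lifting $(1,0)$ such that $B'[1/b]=B[1/b]$.

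The pair $(B',IB')$ is henselian, because $B'$ is integral over $A$. So $(1,0)$ lifts to an idempotent $\epsilon\in B'$, and $b$ is invertible in the factor $\epsilon B'$. Hence $\epsilon B=\epsilon B'$. This algebra is integral and of finite type over $A$, so it is finite. Lift $\epsilon$ to a function on $\widetilde M$, and let $\widetilde M'$ be the affine open subset where this function is invertible. We may choose the lift to be $1$ on $M$, since $\epsilon$ is $1$ on $M\cap Z(\tilde s)$. Then $(\widetilde M',\widetilde E,\tilde s)$ is a chart over $A$ with reduction $(M,E,s)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:lift} and \ref{thm:univ}}\label{sec:proof}
Let $\alpha\in\CH^i(X)$. By Theorem \ref{thm:moving}, we have $\alpha=\sum_jn_j[c_j]$ for finitely many charts $c_j$ over $X$ and integers $n_j$.

In the situation of Theorem \ref{thm:lift}, Proposition \ref{prop:lift chart} lifts each $c_j$ to a chart $\tilde c_j$ over $A$. By Lemma \ref{lem:base change}, the class $\sum_jn_j[\tilde c_j]\in\CH^i(A)$ restricts to $\alpha$.

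For Theorem \ref{thm:univ}, write $\cO(X)$ as a quotient of a polynomial ring over $\Z$, possibly in infinitely many variables. Let $A$ be the henselization of this ring along the kernel. By Proposition \ref{prop:lift chart}, the $c_j$ lift to charts over $A$. The ring $A$ is a filtered colimit of smooth $\Z$-algebras. A chart consists of finitely presented data, and finiteness of its zero scheme descends to some stage of the colimit. So the lifted charts come from charts $c_j'$ over a smooth affine $\Z$-scheme $S$, along a morphism $\Spec(A)\to S$. Let $h:X\to S$ be the composite, and put $\beta=\sum_jn_j[c_j']$. Then $h^*\beta=\alpha$ by Lemma \ref{lem:base change}. \qed

\subsection{Some consequences}\label{sec:cor}

\begin{cor}\label{cor:formal}
Let $R$ be a discrete valuation ring with uniformizer $\pi$, and let $\mathcal{X}$ be a smooth affine $R$-scheme with special fiber $X$. Let $A$ be the henselization or the completion of $\cO(\mathcal{X})$ along $(\pi)$. Then $\CH^i(A)\to\CH^i(X)$ is surjective for every $i$.
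\end{cor}

\begin{proof}
In both cases $A$ is regular and $(A,\pi A)$ is henselian, so Theorem \ref{thm:lift} applies.
\end{proof}

For a regular scheme, let $F^iK_0\subset K_0$ be the subgroup generated by the classes of coherent sheaves supported in codimension at least $i$.

\begin{cor}\label{cor:K0}
In the situation of Theorem \ref{thm:lift}, the isomorphism $K_0(A)\simeq K_0(X)$ maps $F^iK_0(A)$ onto $F^iK_0(X)$ for every $i$.
\end{cor}

\begin{proof}
Let $N\to X$ be the normal bundle of $X$ in $\Spec(A)$. On both $K_0$ and the Chow groups, restriction to $X$ is the specialization to $N$, followed by the inverse of the pull-back from $X$ to $N$. Specialization sends a subvariety to its normal cone, which has the same codimension. The pull-back maps $F^iK_0(X)$ onto $F^iK_0(N)$, since it is surjective on Chow groups. So restriction preserves $F^\bullet$, and it is compatible with the surjections $\CH^i\to\gr^i_FK_0$. By Theorem \ref{thm:lift}, it is surjective on each $\gr^i_F$. As the filtration on $K_0(X)$ is finite, it is surjective on each $F^i$.
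\end{proof}

\begin{cor}\label{cor:operations}
Let $k$ be a field and let $n\ge0$. Let $\theta,\theta':\CH^i/n\to\CH^j/n$ be operations on smooth quasi-projective $k$-schemes that commute with pull-backs. Suppose that they agree on $\beta|_{S_k}$ for every smooth affine $\Z$-scheme $S$ and every $\beta\in\CH^i(S)$. Then $\theta=\theta'$.
\end{cor}

\begin{proof}
By Jouanolou's trick, a smooth quasi-projective scheme has a torsor under a vector bundle whose total space is affine. The pull-back to this torsor is bijective on Chow groups. So it suffices to compare $\theta$ and $\theta'$ on smooth affine schemes, where Theorem \ref{thm:univ} applies.
\end{proof}

\subsection{Final remarks}

\begin{remk}\label{remk:inj}
Theorem \ref{thm:lift} settles the surjectivity of the restriction map, but we have not proved its injectivity. By Corollary \ref{cor:K0}, the kernel is contained in the kernel of $\CH^i(A)\to\gr^i_FK_0(A)$. To show that it vanishes by the present method, one would need a version of Theorem \ref{thm:moving} that also describes the relations among finite Euler classes.
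\end{remk}

\begin{remk}
The henselization in Corollary \ref{cor:formal} cannot be replaced by a Zariski localization, even for $i=1$. Let $E$ be an elliptic curve over $\mathbb{Q}$ with $E(\mathbb{Q})=0$, and let $p\ge5$ be a prime of good reduction. Let $\mathcal{X}$ be the complement of the zero section in its smooth proper model over $\Z_{(p)}$. Then $\mathcal{X}$ and all its localizations have trivial Picard group, while the special fiber has Picard group $E(\mathbb{F}_p)\ne0$. In our proof, the henselian hypothesis is used to split off the finite part of the zero scheme in Proposition \ref{prop:lift chart}.
\end{remk}

\end{document}
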